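# The worst-case Kurdyka–Łojasiewicz exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the largest Kurdyka–Łojasiewicz (KL) exponent of a real polynomial of degree $d$ in $n$ variables is $1-1/N$, where
$$\tfrac18(d-1)^n\le N\le (d-1)^n+1.$$
The previous upper and lower bounds differed by a factor exponential in $n$. The upper bound comes from a general principle for nonsmooth functions: if the subdifferential has algebraic degree $\delta$, then the KL exponent is at most $\delta/(\delta+1)$. This degree has a calculus that needs no constraint qualification. We also remove the isolated-zero hypothesis from Kollár's error bound for polynomial inequalities, and we answer negatively his 1999 question whether its exponent can be lowered to $d^n$. Finally, we determine the worst-case convergence exponent of descent sequences on polynomials up to an absolute constant.

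## 1. Introduction

Let $f:\mathbb R^n\to\mathbb R\cup\{\infty\}$ be proper and lower semicontinuous (lsc). Write $\partial f$ and $\hat\partial f$ for its limiting and regular subdifferentials, and $\iota_C$ for the indicator function of a set $C$. We say that $f$ satisfies **KL($N$)** at $\bar x\in\operatorname{dom}f$ if there are $c,\nu>0$ such that
$$\operatorname{dist}(0,\partial f(x))\ge c\,(f(x)-f(\bar x))^{1-1/N}$$
whenever $\|x-\bar x\|<\nu$ and $0<f(x)-f(\bar x)<\nu$. Thus KL($N$) means KL exponent $1-1/N$.

The exponent controls the convergence rate of first-order methods, but it is hard to determine. Li and Pong [LP] developed calculus rules for it and proved KL(2) for many piecewise quadratic models. Later work treats further operations and special classes [YLP, JO, CPQ]. We address the general question: how large can the exponent be, given only the algebraic complexity of the model?

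Throughout, $d\ge2$.

### 1.1 Previous results

**Polynomials.** Let $N(n,d)$ be the infimum of the $N$ such that every real polynomial of degree at most $d$ in $n$ variables satisfies KL($N$) everywhere. To my knowledge, the best general bound is that of D'Acunto and Kurdyka [DK]:
$$N(n,d)\le d(3d-3)^{n-1}.$$
The bound $(d-1)^n+1$ was known at strict local extrema (Gwoździewicz [G]) and for $n=2$ (Nguyen, Pham and Hoang [NPH]). The standard lower bound is $2(d/2)^n$ for even $d$, with modest improvements from special plane curves [K, Example 1 and Remark 5]. For a maximum of $r$ polynomials, Li, Mordukhovich and Pham [LMP] proved KL($N$) with $N=(d+1)(3d)^{n+r-2}$.

**Systems.** Let $L(n,d)$ be the infimum of the $L$ with the following property. For all real polynomials $f_1,\dots,f_r$ of degree at most $d$ with $S=\{x: f_i(x)\le0\ \forall i\}\ne\emptyset$, an error bound
$$\operatorname{dist}(x,S)^L\le C\max_i\,[f_i(x)]_+\tag{1}$$
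holds on every compact set.

- For an isolated solution, Kollár [K] obtained the exponent $B(n-1)d^n$, where $B(m)=\binom m{\lfloor m/2\rfloor}$. He noted the lower bound $d^n$ and asked whether $d^n$ always suffices [K, Remark 5].
- Without isolatedness, the known exponents are $d(6d-3)^{n-1}$ for equations [KS], $(d+1)(3d)^{n+r-1}$ for $r$ inequalities [LMP], and $d^{O(n^2)}$ independently of $r$ [BM].

### 1.2 New results

**Theorem 1.** For all $n\ge1$ and $d\ge2$,
$$\tfrac18(d-1)^n\le N(n,d)\le (d-1)^n+1.$$

The upper bound is a special case of a general principle. Let $\omega=\sum v_i\,dx_i$ on $\mathbb C^n\times\mathbb C^n$. A *Lagrangian variety* is an irreducible algebraic variety $\Lambda\subset\mathbb C^{2n}$ of dimension $n$ on whose smooth part $\omega$ is closed.

The *degree* of a rational map $\Lambda\dashrightarrow\mathbb C^n$ is the number of points in a general fibre. It is $0$ if the map is not dominant. Let $\delta(\Lambda)$ be the largest degree of a projection of $\Lambda$ to $n$ of the $2n$ coordinates. Then $1\le\delta(\Lambda)\le\deg\Lambda$.

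Let $\delta(f)$ be the least $\delta$ such that the graph of $\partial f$ lies in finitely many Lagrangian varieties with $\delta(\Lambda)\le\delta$. Define $\Delta(f)$ in the same way using $\deg\Lambda$. Thus $\delta(f)\le\Delta(f)$.

**Theorem 2.** If $f$ is proper and lsc, has subanalytic graph, and $\delta(f)<\infty$, then $f$ satisfies KL($\delta(f)+1$) at every point of its domain. Every proper lsc semialgebraic function has $\delta(f)<\infty$. The following rules hold for proper lsc functions.

**(a)** $\delta(\min_i f_i)\le\max_i\delta(f_i)$ for finite minima, and likewise for $\Delta$.

**(b)** $\Delta\big(Q(x_1,\dots,x_m)+\sum_i f_i(x_i)\big)\le\prod_i\Delta(f_i)$ for every quadratic $Q$.

**(c)** If $Q$ is quadratic, $g$ is a polynomial of degree at most $d$ on $\mathbb R^k$, $B$ is linear and $C$ is a polyhedron, then $\Delta(Q+g\circ B+\iota_C)\le(d-1)^k$.

**(d)** If $p_i,g_j$ are finitely many polynomials of degree at most $d$ on $\mathbb R^n$ and $C=\{g_j\le0\ \forall j\}$, then $\delta(\max_ip_i+\iota_C)+1\le(2d-1)^n$.

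By (a) and (c), the upper bound of Theorem 1 holds for all piecewise polynomial functions with polyhedral pieces. The case $d=2$ is the exponent $1/2$ of [LP, Corollary 5.2]. Rule (d) needs no constraint qualification and does not depend on the number of polynomials.

Rule (b) gives explicit exponents for the models listed as future work in [LP, §6].

- The augmented Lagrangian $f(x)+g(y)+z^T(x-y)+\frac\beta2\|x-y\|^2$ has $\Delta\le\Delta(f)\Delta(g)$.
- Least squares with the penalty $\lambda\sum\log(1+\alpha|x_i|)$ satisfies KL($2^n+1$). With the penalty $\lambda\sum\alpha|x_i|/(1+\alpha|x_i|)$ it satisfies KL($3^n+1$). Indeed, the scalar subdifferentials lie on the curves $t=0$ and $v(1\pm\alpha t)^j=\pm\lambda\alpha$, with $j=1$ and $j=2$ respectively.

**Theorem 3.**

**(a)** The error bound (1) holds for every system, with exponent
$$H(n,d)=\max_{1\le k\le n}\binom{n-1}{k-1}d^k(d-1)^{n-k}\le B(n-1)\,d^n.$$

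**(b)** For $n\ge5$ and $d>5n$,
$$L(n,d)\ge\frac{2^{n/4}}{2n}\,(d-5n)^n.$$
Also $L(17,d)>d^{17}$ for $d\ge6000$. Both lower bounds come from systems with $S=\{0\}$.

So the answer to Kollár's question is negative, and the factor $B(n-1)$ cannot be replaced by any subexponential function of $n$.

Following [ABS], call $(x^k)$ a *descent sequence* for $f$ if there are $a,b>0$ with
$$f(x^{k+1})+a\|x^{k+1}-x^k\|^2\le f(x^k),\qquad \operatorname{dist}(0,\partial f(x^{k+1}))\le b\|x^{k+1}-x^k\|.$$
This is the standard framework for gradient, projected gradient and proximal methods.

**Theorem 4.** Let $d\ge3$.

**(a)** Let $f$ be a polynomial of degree at most $d$ plus the indicator of a polyhedron. Every bounded descent sequence converges to some $\bar x$, and $\|x^k-\bar x\|=O\big(k^{-1/((d-1)^n-1)}\big)$.

**(b)** Some polynomial of degree at most $d$ has a descent sequence with $\|x^k\|\asymp k^{-1/(N-2)}$, where $N>2$ and $N\ge\frac18(d-1)^n$.

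**(c)** Let $n\ge3$ and $d\ge4n$. There are $N\ge(d-3n)^n/n$ and a polynomial $f$ of degree $d$, minimized over $\mathbb R^n_+$ at $0$, with the following property. For every step size $\eta>0$, there is a nonempty open set of starting points from which exact gradient descent stays in $\mathbb R^n_+$ and satisfies $\|x^k\|\asymp k^{-1/(N-2)}$.

**Sources of ideas.** Computing Łojasiewicz exponents on a normalized blow-up, and the differentiation in Step 2 below, go back to Lejeune-Jalabert and Teissier [LT]; see also [T, Ha]. Bounding orders along exceptional divisors by degrees is an idea from the effective Nullstellensatz [EL, Hi]. We combine these ideas on the graph of the subdifferential. The number $H(n,d)$ and the generic rescaling in §6 are Kollár's. The chain in §7 modifies the classical example [K, Example 1].

## 2. Standard tools

We use resolution of singularities, basic properties of normal varieties, and the analytic curve selection lemma for subanalytic sets. We also use that the critical values of a polynomial map lie in a proper algebraic subset, and the following two results.

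**Bézout's inequality** [MS]. Consider $a+b$ polynomial equations in $(x,\lambda)\in\mathbb C^a\times\mathbb C^b$, the $i$-th having degree at most $d_i$ in $x$ and $e_i$ in $\lambda$. The number of isolated solutions is at most the coefficient of $X^aY^b$ in $\prod_i(d_iX+e_iY)$. Positive-dimensional components may also be present.

**Projection formula** [BDLS, Proposition 4 and Corollary 9]. Let $f$ be lsc and globally subanalytic. Then $\operatorname{dom}f$ is a finite disjoint union of globally subanalytic $C^1$ manifolds $M$, on each of which $f$ is $C^1$ and
$$\partial f(x)\subset\nabla_Mf(x)+(T_xM)^\perp.\tag{2}$$
The inclusion survives refinement of the partition. So if $f$ is semialgebraic, we may take each $M$ to be a connected Nash manifold on which $f$ is Nash.

## 3. The degree principle

Let $N\ge2$ be an integer. Call a Lagrangian variety $\Lambda$ *$N$-admissible* if at least one of the following holds.

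**(A1)** $\delta(\Lambda)\le N-1$.

**(A2)** $\omega=dP$ on the smooth part of $\Lambda$ for a polynomial $P(x)$, and every rational map
$$\big((x_i)_{i\in I},\ (v_j/v_l)_{j\in J},\ P\big):\Lambda\dashrightarrow\mathbb C^n,\qquad |I|+|J|=n-1,\quad l\notin J,\quad v_l\not\equiv0,$$
has degree at most $N$.

Condition (A2) is needed only for Theorem 3(a).

**Proposition 5.** Let $\Lambda$ be $N$-admissible, and let $\gamma(t)=(x(t),v(t))$ be a holomorphic arc in $\Lambda$ with $v(0)=0$. Then, as $t\to0$,
$$\Big|\int_0^t\gamma^*\omega\Big|^{N-1}=O\big(\|v(t)\|^N\big).$$

*Proof.* We may assume $v(t)\not\equiv0$. Let $\Gamma\subset\Lambda\times\mathbb P^{n-1}$ be the closure of the graph of $[v_1:\dots:v_n]$. Let $X\to\Gamma$ be the normalization and $\pi:Y\to X$ a resolution.

The map $Y\to\Lambda$ is proper and surjective. So $\gamma$ lifts to $Y$ after $t$ is replaced by a power of $t$, which does not affect the claim. Let $a\in X$ be the image of the initial point of the lift. Choose $l$ such that the $l$-th homogeneous coordinate is nonzero at $a$, and restrict $X$ to the open set where it is nonzero. All $v_j/v_l$ are then regular on $X$.

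*Step 1: a primitive near $a$.* The pullback of $\omega$ to $Y$ is holomorphic and closed. On the compact analytic set $Z=\pi^{-1}(a)$ the functions $x_i$ are constant. Hence every local primitive of $\omega$ is locally constant on $Z$.

At each point of $Z$ there is therefore exactly one germ of a primitive that vanishes on $Z$. These germs glue to a primitive on a neighbourhood of $Z$. Since $\pi$ is proper and birational and $X$ is normal, this primitive descends to a holomorphic function $F$ near $a$. It satisfies $F(a)=0$ and $dF=\omega$ at smooth points, and it equals $\int_0^t\gamma^*\omega$ along the lifted arc. We may assume $F\not\equiv0$.

Let $E'$ be a local irreducible component at $a$ of the hypersurface $\{v_l=0\}$, and let $E$ be the algebraic component containing it. Let $q\ge1$ and $p$ be the orders of $v_l$ and $F$ along $E'$. By normality, $X$ is smooth at a general point of $E'$.

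*Step 2: $p\ge q+1$.* Every $v_j$ vanishes to order at least $q$ along $E'$. So do all coefficients of $dF=\sum v_j\,dx_j$ in local coordinates at a general point of $E'$. Thus $F$ is constant on $E'$, with value $F(a)=0$. Integrating in a transverse coordinate gives $p\ge q+1$.

*Step 3: $q\le N-1$.* Normalization is finite, so the image of $E$ in $\mathbb C^n\times\{0\}\times\mathbb P^{n-1}$ has dimension $n-1$. Hence there are $n-1$ functions
$$z=\big((x_i)_{i\in I},(v_j/v_l)_{j\in J}\big)$$
whose restrictions to $E$ are algebraically independent. At a general point of $E'$, the functions $(z,u)$ are local coordinates on $X$ for any reduced local equation $u$ of $E'$.

Suppose (A1) holds. Extracting a root of a unit, choose $u$ with $v_l=u^q$. The map $(z,v_l)=(z,u^q)$ takes every value in a nonempty open set at least $q$ times, so its degree is at least $q$. This map differs from the coordinate projection $(x_I,v_J,v_l)$ by a birational transformation of the target. Hence $q\le\delta(\Lambda)\le N-1$.

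Suppose (A2) holds. Then $F=P-P(a)$ near $a$. Choose $u$ with $F=u^p$. The same reasoning gives $p\le\deg(z,P)\le N$, and Step 2 gives $q\le N-1$.

*Step 4: conclusion.* Along every $E'$, the meromorphic function $F^{N-1}/v_l^N$ has order
$$(N-1)p-Nq\ \ge\ N-1-q\ \ge\ 0.$$
On a normal space, a meromorphic function with no poles in codimension one is holomorphic. So $F^{N-1}/v_l^N$ is bounded near $a$, and the claim follows. ∎

**Proposition 6.** Let $f$ be proper and lsc with subanalytic graph, and let $\bar x\in\operatorname{dom}f$. Suppose that for some $\nu>0$, finitely many $N$-admissible varieties contain all pairs $(x,v)$ with
$$v\in\partial f(x),\qquad\|x-\bar x\|<\nu,\qquad0<f(x)-f(\bar x)<\nu.\tag{3}$$
Then $f$ satisfies KL($N$) at $\bar x$.

*Proof.* Assume $f(\bar x)=0$. Replace $f$ by $\min(f,\nu)$ on the closed ball of radius $\nu$ about $\bar x$, and by $\infty$ outside it. This does not change the pairs in (3). Since an lsc function is bounded below on a compact set, the new graph is bounded. So $f$, and hence the graph of $\partial f$, is now globally subanalytic.

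Suppose KL($N$) fails. Then $(\bar x,0,0,0)$ lies in the closure of the subanalytic set
$$\{(x,v,y,\eta):\ (3)\text{ holds},\ y=f(x),\ \|v\|^N<\eta\,y^{N-1},\ 0<\eta<1\}.$$
Curve selection gives a real-analytic arc $(x,v,y,\eta)(t)$ that starts at this point and lies in the set for small $t>0$.

By the identity theorem, the complexification of $(x(t),v(t))$ lies in one of the given varieties. For small $t>0$ the point $x(t)$ stays in one manifold of (2), so $y'=\langle v,x'\rangle$. Proposition 5 now gives
$$y^{N-1}\le C\|v\|^N<C\eta\,y^{N-1}.$$
This is impossible as $\eta\to0$. ∎

## 4. Proof of Theorem 2

The first assertion is Proposition 6 with (A1).

If $f$ is semialgebraic, each set $\{(x,v):x\in M,\ v\in\nabla_Mf(x)+(T_xM)^\perp\}$ is a connected Nash manifold of dimension $n$ on which $\omega=df$. Its complex Zariski closure is irreducible of dimension $n$. The form $d\omega$ vanishes at a Zariski-dense set of smooth points of this closure, and hence at all of them. So (2) gives $\delta(f)<\infty$.

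For the rules, it suffices to cover the graph of $\hat\partial f$, because a finite union of varieties is closed.

**(a)** A regular subgradient of $\min_if_i$ at $x$ is a regular subgradient of each $f_i$ that attains the minimum at $x$.

**(b)** A regular subgradient of a separable sum is a tuple of regular subgradients. A product of Lagrangian varieties is Lagrangian, and degrees multiply. Adding $Q$ applies the affine automorphism $(x,v)\mapsto(x,v+\nabla Q(x))$. This preserves degrees and changes $\omega$ by $dQ$.

**(c)** Put $p=Q+g\circ B$. Let $A$ be the affine hull of the face of $C$ that contains $x$ in its relative interior, and let $A^\perp$ be its normal space. If $v$ is a regular subgradient at $x$, then $(x,v)$ lies in
$$\Lambda_A=\{(x,\nabla p(x)+\xi):x\in A_{\mathbb C},\ \xi\in A^\perp_{\mathbb C}\}.$$
This variety is isomorphic to $\mathbb C^n$, and $\omega=dp$ on it.

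Introduce $y=\nabla g(Bx)\in\mathbb C^k$. The intersection of $\Lambda_A$ with a general affine $n$-plane is described, in the unknowns $(x,\xi,y)$, by $n$ linear equations and $k$ equations of degree at most $d-1$. So $\deg\Lambda_A\le(d-1)^k$.

Taking $Q=0$, $B=\mathrm{id}$ and $C=\mathbb R^n$ proves **the upper bound in Theorem 1**.

**(d)** We perturb the problem and show that the degree bound survives the limit.

*The perturbation.* For a nonempty index set $I$, an index $i_0\in I$ and an index set $J$, put
$$p=p_{i_0},\qquad G=\big((p_i-p)_{i\in I\setminus i_0},(g_j)_{j\in J}\big):\mathbb C^n\to\mathbb C^k.$$
Choose real numbers $a_i$ and $b_j>0$ such that, for every choice of indices, the vector $c=((a_{i_0}-a_i)_i,(b_j)_j)$ avoids the Zariski closure of the critical values of $G$. A general choice works. Then $\varepsilon c$ is a regular value of $G$ for all $\varepsilon$ in a cofinite set $U\subset\mathbb C\setminus\{0\}$. Define
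$$W=\{(\varepsilon,x,v):\ \varepsilon\in U,\ G(x)=\varepsilon c,\ v-\nabla p(x)\in\operatorname{im}DG(x)^T\}.$$
This set is closed in $U\times\mathbb C^{2n}$. If nonempty, it is smooth of pure dimension $n+1$. Its nonempty fibres $W_\varepsilon$ are smooth of dimension $n$, and $\omega=dp$ on them.

*The sets $\overline W\cap\{\varepsilon=0\}$ cover the graph of $\hat\partial f$.* Let $v\in\hat\partial f(x)$. By [RW, Proposition 8.5], there is a $C^1$ function $h$ with $\nabla h(x)=v$ such that $x$ is the unique minimizer of $f-h$ on a small closed ball about $x$. For $\varepsilon>0$, let $x_\varepsilon$ minimize
$$\max_i(p_i+\varepsilon a_i)-h$$
on that ball, subject to $g_j\le\varepsilon b_j$ for all $j$.

Since $x$ is feasible, every cluster point of $x_\varepsilon$ as $\varepsilon\downarrow0$ minimizes $f-h$. Hence $x_\varepsilon\to x$. Along some sequence $\varepsilon\downarrow0$ the active sets $I,J$ are constant. Then $x_\varepsilon$ locally minimizes $p-h$ on the manifold $\{G=\varepsilon c\}$, so $(\varepsilon,x_\varepsilon,\nabla h(x_\varepsilon))\in W$. Therefore $(0,x,v)\in\overline W$.

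*The components are Lagrangian.* Each irreducible component $\Lambda$ of $\overline W\cap\{\varepsilon=0\}$ has dimension $n$. Choose a divisor over $\Lambda$ in the normalization of $\overline W$. At a general point of this divisor, take local coordinates $(u,z)$ in which $\varepsilon$ is a power of $u$.

This gives a holomorphic family of maps $\phi_u(z)\in\mathbb C^{2n}$. Here $\phi_0$ is a local parametrization of $\Lambda$ at a general point, and $\phi_u$ maps into $W_\varepsilon$ for small $u\ne0$. Since $\phi_u^*d\omega=0$ for $u\ne0$, the same holds for $u=0$. Thus $\Lambda$ is Lagrangian.

*The degree bound.* Suppose the projection to $i$ of the $x$-coordinates and $n-i$ of the $v$-coordinates has degree $m>0$ on $\Lambda$. At the $m$ points of a general fibre, the projection is nonsingular and the families $\phi_u$ exist. By the implicit function theorem, the same fibre contains at least $m$ isolated points on $W_\varepsilon$ for small $\varepsilon\ne0$.

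Write $v=\nabla p+DG^T\lambda$, where $\lambda\in\mathbb C^k$ is unique. These points are then isolated solutions of $k$ equations of bidegree at most $(d,0)$ and $n-i$ equations of bidegree at most $(d-1,1)$ on $\mathbb C^{n-i}\times\mathbb C^k$. Hence
$$m\le\binom{n-i}kd^k(d-1)^{n-i-k}\le\binom nkd^k(d-1)^{n-k}<(2d-1)^n.\qquad∎$$

## 5. The lower bound in Theorem 1

We construct weighted homogeneous polynomials in which one weight is exponentially small.

**Lemma 7.** Let $x^{a_1},\dots,x^{a_n}$ be monomials in $n$ variables. Suppose that the equations $\langle a_j,w\rangle=1$ have a unique solution $w$, and that all its entries are positive. Let $w_i$ be the smallest entry and put $N=1/w_i$. Then some real linear combination $f$ of these monomials satisfies
$$f(\gamma(s))=s^N/N,\qquad\|\nabla f(\gamma(s))\|=s^{N-1}\qquad\text{on }\gamma(s)=(s^{Nw_1},\dots,s^{Nw_n}),\ s>0.\tag{4}$$
In particular, KL($N'$) fails at $0$ for every $N'<N$.

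*Proof.* The matrix $A$ with rows $a_j$ is invertible. Let $c$ solve $A^Tc=\mathbf e_i$, the $i$-th unit vector, and put $f=\sum c_jx^{a_j}$. Each monomial equals $s^N$ on $\gamma(s)$. So there
$$x_k\partial_kf=s^N(A^Tc)_k,\qquad f=s^N\,c^TAw=s^Nw_i.$$
Since $\gamma_i(s)=s$, this gives (4). ∎

Put $e=d-1$ and $h=\lfloor d/2\rfloor$.

*Small cases.* The polynomial $x_1^d$ gives $N(n,d)\ge d$. This suffices if $d=2$, if $n=1$, or if $d=3$ and $n\le3$. For $n=2$, the monomials $y^{h+1}$ and $s^{d-h}y^h$ give $1/w_s=(d-h)(h+1)\ge d^2/4$.

*The chain.* In the remaining cases, use variables $s,y,x_1,\dots,x_m$ with $m=n-2$. Start with the $m$ monomials
$$x_1^ex_2,\quad x_2^ex_3,\quad\dots,\quad x_{m-1}^ex_m,\quad x_m^e.$$
Write the weight of $x_j$ as $w_j=(1+\epsilon_j)/d$. The weight equations become $\epsilon_m=1/e$ and $\epsilon_j=-\epsilon_{j+1}/e$. Therefore
$$0<w_j\le1/e,\qquad\epsilon_1=(-1)^{m-1}e^{-m}.$$
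Two more monomials will turn the small deviation $\epsilon_1$ into the weight of $s$.

*Case $d\ge4$, $n\ge3$.* Write $d=2h+r$ with $r\in\{0,1\}$. Add the monomials
$$s^ay^hx_1^r,\qquad s^by^{h-1}x_1^{r+2},\qquad(a,b)=\begin{cases}(h,0)&m\text{ odd},\\(0,h-1)&m\text{ even}.\end{cases}$$
Both have degree at most $d$. Eliminating $w_y$ from their weight equations gives
$$((h-1)a-hb)\,w_s=dw_1-1=\epsilon_1.$$
Hence
$$1/w_s=h(h-1)e^{n-2}\ge e^n/8,$$
because $e\le2h$ and $h\ge2$. The remaining weight is positive, since $hw_y=1-rw_1-aw_s\ge1-\frac13-\frac13$.

*Case $d=3$, $n\ge4$.* Add the monomials $yx_1$ and $yx_2$, multiplying by $s$ the one whose $x$-variable has the smaller weight. Then $w_y=1-\max(w_1,w_2)>0$ and $w_s=|w_1-w_2|=2^{-(n-2)}$.

In both cases the weights are unique and positive, and Lemma 7 gives $N(n,d)\ge e^n/8$. Theorem 1 is proved. ∎

## 6. Proof of Theorem 3(a)

Put $N=H(n,d)$. Dividing the $f_i$ by positive constants does not affect the claim. After a general such rescaling, for every nonempty index set $T$ the vector $(1,\dots,1)$ avoids the Zariski closure of the critical values of $(f_j)_{j\in T}$. So $(\eta,\dots,\eta)$ is a regular value of all these maps for $\eta$ in a cofinite set $U\subset\mathbb C$.

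For $|T|=k$, let $W_T\subset\mathbb C^{2n}$ consist of the pairs $(x,v)$ such that the $f_j(x)$, $j\in T$, have a common value in $U$ and
$$v=\sum_{j\in T}\lambda_j\nabla f_j(x),\qquad\sum_{j\in T}\lambda_j=1.$$
The gradients are independent, so $\lambda$ is unique. The set $W_T$ is empty or smooth of pure dimension $(n-k+1)+(k-1)=n$. On it $\omega=dP$, where $P$ is any $f_j$ with $j\in T$. So the closure $\Lambda$ of each component of $W_T$ is Lagrangian.

We check (A2). Consider one of the maps in (A2), with $|I|=i$. The points of a general fibre lie in $W_T$ and have $v_l\ne0$. They give isolated solutions, in $\mathbb C^{n-i}\times\mathbb C^{k-1}$, of

- the $k$ equations $f_j=\eta$, of bidegree at most $(d,0)$, and
- the $n-1-i$ equations $v_j=t_jv_l$, of bidegree at most $(d-1,1)$.

There are at most $\binom{n-1-i}{k-1}d^k(d-1)^{n-i-k}\le N$ such solutions. So $\Lambda$ is $N$-admissible.

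Let $\Phi=\max_if_i$. Its subdifferential is the convex hull of the active gradients, and all small positive numbers lie in $U$. By Proposition 6, $\Phi$ satisfies KL($N$) at every zero $\bar x$. Put $\psi=[\Phi]_+^{1/N}$. There is then $\kappa>0$ such that $\operatorname{dist}(0,\partial\psi(y))\ge2\kappa$ for all $y\notin S$ near $\bar x$.

For $x$ near $\bar x$, let $y$ minimize the coercive function $\psi(y)+\kappa\|y-x\|$. Then $\kappa\|y-x\|\le\psi(x)$, so $y$ is also near $\bar x$. If $y\notin S$, Fermat's rule would give a subgradient of $\psi$ at $y$ of norm at most $\kappa$. So $y\in S$, and
$$\operatorname{dist}(x,S)\le\psi(x)/\kappa.$$
Near points where $\Phi\ne0$ the error bound is trivial. Compactness completes the proof. ∎

## 7. Proof of Theorem 3(b)

The construction uses $r$ quadratic relations among quantities $u_j$ of degree about $d$. Imposed separately, these relations would have degree about $2d$, and each would double the exponent. The AM–GM inequality lets us impose them all by one monomial inequality in the $u_j$. Taking a root of that monomial brings its degree back to $d$, at the cost of only a factor $O(r)$ in the exponent.

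### 7.1 A chain in which a monomial has a root

Let $K\ge2$ and $e\ge1$ be integers, and let $c_1,\dots,c_D$ be integers coprime to $K$. Put $c_0=0$. Choose integers $e_j\in[e,e+K)$ with
$$c_je_j\equiv c_{j-1}\pmod K,\qquad 1\le j\le D.$$
Put $k_j=1$ for $j<D$ and $k_D=K$. In the variables $x_0,\dots,x_D$, define
$$u_j=\frac{x_{j-1}^{e_j}}{x_j^{k_j}},\qquad M=\prod_{j=1}^Dx_j^{k_j}.\tag{5}$$
In $\prod u_j^{c_j}$, the exponent of $x_j$ is $c_{j+1}e_{j+1}-c_j$ for $j<D$, and the exponent of $x_D$ is $-Kc_D$. All these are divisible by $K$. So
$$\prod_ju_j^{c_j}=(x^m)^K\qquad\text{for some }m\in\mathbb Z^{D+1}.\tag{6}$$

Write $m=m^+-m^-$ for the positive and negative parts. Suppose that the positive $c_j$ sum to at most $K$, and that the absolute values of the negative $c_j$ do too. Then $K\deg x^{m^\pm}\le K(e+K)+K^2$, that is,
$$\deg x^{m^\pm}\le e+2K.\tag{7}$$

### 7.2 Many quadratic relations in one inequality

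Let $r=\lfloor(n-1)/4\rfloor$ and $D=4r$. For positive numbers $u_1,\dots,u_D$, write
$$\alpha_i=u_{4i-3},\qquad\beta_i=u_{4i-2}\qquad(1\le i\le r),\qquad\alpha_{r+1}=1.$$
Impose the linear relations
$$u_{4i-1}=3-2\alpha_i,\qquad2u_{4i}=3-\beta_i,\qquad\beta_i=2\alpha_i-\alpha_{i+1}\qquad(1\le i\le r).\tag{8}$$
Define $R_i$ and the integers $c_j$ by
$$R_i=\frac{\alpha_i^4\,u_{4i}^4}{\beta_i\,u_{4i-1}\,\alpha_{i+1}^3},\qquad\prod_{i=1}^rR_i=\prod_{j=1}^Du_j^{c_j}.$$
Each $c_j$ lies in $\{4,1,-1\}$, and $c_1=c_D=4$. The positive $c_j$ sum to $5r+3$, and the negative ones sum to $-2r$.

Put $B_i=\beta_iu_{4i-1}$, $C_i=\alpha_{i+1}$ and $a_i=1-\alpha_i$. Under (8), direct expansion gives
$$\alpha_iu_{4i}=\frac{B_i+3C_i}4,\qquad B_i-C_i=2\big((1+a_i)a_{i+1}-2a_i^2\big).\tag{9}$$
By AM–GM,
$$R_i=\frac{\big((B_i+3C_i)/4\big)^4}{B_iC_i^3}\ge1,$$
with equality exactly when $B_i=C_i$. Moreover, $R_i-1=O((B_i-C_i)^2)$ near $B_i=C_i=1$.

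### 7.3 The system

Let $K$ be the odd member of $\{5r+3,5r+4\}$, and let $e=d-5n$. Apply §7.1 with the $c_j$ above. Impose the following constraints, counting each equation as two inequalities.

1. $x_j\ge0$ for all $j$, and $x_{j-1}^{e_j}\le2x_j^{k_j}$ and $x_j^{k_j}\le2x_{j-1}^{e_j}$ for $1\le j\le D$.
2. The equations (8) and the equation $u_1+x_D^e=1$, each multiplied by $M$.
3. $x^{m^+}-x^{m^-}\le0$.

These are polynomial constraints. By (7) and $\deg M=D-1+K$, their degrees are at most
$$e+2K+D\le e+14r+8\le d.$$

*The only solution is $0$.* None of the polynomials has a constant term, since $m_0>0>m_D$. So $0$ is a solution. By constraint 1, any other solution has all coordinates positive. Constraint 3 and (6) then give $\prod R_i\le1$, so $B_i=C_i$ for every $i$. Since $a_{r+1}=0$, (9) forces $a_r=0$, then $a_{r-1}=0$, and so on down to $a_1=0$. But constraint 2 gives $a_1=x_D^e>0$, a contradiction.

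*An almost feasible curve.* For small $\tau>0$, put
$$a_1=\tau^e,\qquad a_{i+1}=\frac{2a_i^2}{1+a_i}\quad(1\le i<r),\qquad a_{r+1}=0.$$
Define the $u_j$ by $\alpha_i=1-a_i$ and (8). They all tend to $1$ as $\tau\to0$. Set $x_D=\tau$, and define $x_{j-1}=(u_jx_j^{k_j})^{1/e_j}$ for $j=D,\dots,1$. Then $x\to0$ and
$$x_0\asymp\tau^{K/(e_1\cdots e_D)}.$$

Constraints 1 and 2 hold exactly. Also $R_i=1$ for $i<r$, while $R_r-1=O(a_r^4)$ and $a_r\asymp\tau^{e2^{r-1}}$. So the only violation is
$$x^{m^+}-x^{m^-}=x^{m^-}\big(R_r^{1/K}-1\big)=O\big(\tau^{e2^{r+1}}\big).$$
Since $\operatorname{dist}(x,S)\ge x_0$, any exponent $L$ in (1) satisfies
$$L\ge\frac{2^{r+1}\,e\,e_1\cdots e_D}K\ge\frac{2^{r+1}}K\,e^{4r+1}.$$

We have used $4r+1$ variables. If variables $z_1,z_2,\dots$ remain, add the constraints $z_1^d=x_0$, $z_2^d=z_1$, and so on. Each keeps $S=\{0\}$ and multiplies the lower bound by $d$. Since $2^{r+1}\ge2^{n/4}$ and $K\le2n$, the first claim follows.

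For $n=17$ we have $r=4$ and $K=23$. Thus, for $d\ge6000$,
$$L(17,d)\ge\tfrac{32}{23}(d-85)^{17}\ge\tfrac{32}{23}\big(1-\tfrac{1445}d\big)d^{17}>d^{17}.\qquad∎$$

## 8. Proof of Theorem 4

**(a)** We use the following result [ABS, Theorem 2.9], [FGP, Theorem 3.4]. Let $f$ be continuous on its closed domain and satisfy KL($N$) everywhere, with $N>2$. Then every bounded descent sequence converges, with $\|x^k-\bar x\|=O(k^{-1/(N-2)})$. Theorem 2 supplies $N=(d-1)^n+1$.

**(b)** Take a polynomial from §5 with its curve (4). It has $N>2$ and $N\ge(d-1)^n/8$. For small $s_0>0$, put
$$s_{k+1}=s_k-s_k^{N-1},\qquad x^k=\gamma(s_k).$$
The curve $\gamma$ is Lipschitz near $0$, and one of its coordinates is $s$. So (4) gives
$$\|x^{k+1}-x^k\|\asymp s_k^{N-1}\asymp\|\nabla f(x^{k+1})\|,\qquad f(x^k)-f(x^{k+1})\asymp s_k^{2N-2}.$$
Thus $(x^k)$ is a descent sequence. Since $s_{k+1}^{2-N}-s_k^{2-N}\asymp1$, we have $\|x^k\|\asymp s_k\asymp k^{-1/(N-2)}$.

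**(c)** Apply §7.1 with $D=n-1$, $K=n$, $e=d-3n\ge n$ and $c_1=\dots=c_D=1$. Put
$$f=M\cdot(1+u_1+\dots+u_D-n\,x^m)+x_D^d.$$
This is a polynomial of degree $d$: we have $\deg M=2n-2$, and the numerators of $u_j$ and $x^m$ have degree at most $e+n$. By (6) and AM–GM, $f\ge0=f(0)$ on $\mathbb R^n_+$.

*Coordinates along the valley.* Put
$$W_0=1,\qquad W_j=e_jW_{j-1}/k_j,\qquad A=\sum_{j=1}^Dk_jW_j,\qquad N=dW_D.$$
Then $2\le W_1\le\dots\le W_D$ and $2W_D<A<N$. Also $N\ge e^n/n$.

Substitute $x_0=s$ and $x_j=s^{W_j}y_j$. The $u_j$ become independent of $s$, so
$$f=s^Ag(y)+s^Ny_D^d$$
for a polynomial $g$. This $g$ has a nondegenerate minimum, with value $0$, at $y=\mathbf 1$. Indeed, the $\log u_j$ are local coordinates there, and in them the Hessian is $I_D-\frac1n\mathbf 1\mathbf 1^T\succ0$.

Now put $\sigma=s^{N-A}$ and $y=\mathbf 1+\sigma z$. Then
$$f=s^N\big(1+\sigma Q(\sigma,z)\big),\qquad Q=\frac{g(\mathbf 1+\sigma z)}{\sigma^2}+\frac{(1+\sigma z_D)^d-1}\sigma.$$
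Here $Q$ is a polynomial, and $Q(0,\cdot)$ is a strictly convex quadratic. Let $Q_*$ be its minimum value, and write $Q_j=\partial Q/\partial z_j$. For bounded $z$, the chain rule gives
$$\frac{\partial f}{\partial x_j}=s^{N-W_j}Q_j\quad(j\ge1),\qquad\frac{\partial f}{\partial x_0}=s^{N-1}\Big(N-\sum_jW_jQ_j+O(\sigma)\Big).\tag{10}$$

*An invariant open set.* Choose $\rho>0$ so small that $|\sum W_jQ_j(0,z)|\le N/2$ on the ellipsoid $Z=\{z:Q(0,z)<Q_*+3\rho\}$. For small $s_*>0$, consider the nonempty open set
$$\Omega=\{x:\ 0<s<s_*,\ z\in Z,\ Q(\sigma,z)<Q_*+2\rho\}\subset\mathbb R^n_+.$$
By (10), a step $x^+=x-\eta\nabla f(x)$ from $\Omega$ satisfies
$$s-s^+\asymp s^{N-1},\qquad y_j^+=\big(y_j-\eta s^{N-2W_j}Q_j\big)\big(1+O(s^{N-2})\big).$$
Since $\sigma^+=\sigma(1+O(s^{N-2}))$, it follows that
$$z_j^+=z_j-\eta s^{A-2W_j}Q_j+O(s^{A-2}).$$
Every $s^{A-2W_j}$ tends to $0$ with $s$ and is at least $s^{A-4}$. For small $s_*$, Taylor's formula therefore gives
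$$Q(\sigma^+,z^+)\le Q(\sigma,z)-\frac\eta2\,s^{A-4}\|\nabla_zQ\|^2+O(s^{A-2}).$$

If $Q(\sigma,z)\ge Q_*+\rho$, then $\|\nabla_zQ\|$ is bounded away from zero, so $Q$ decreases. Otherwise $Q$ increases by less than $\rho$. In both cases $Q(\sigma^+,z^+)<Q_*+2\rho$. Since $\sigma^+$ is small, this also gives $z^+\in Z$.

So $\Omega$ is invariant. Along every orbit in it, $s_k-s_{k+1}\asymp s_k^{N-1}$. Hence $\|x^k\|\asymp s_k\asymp k^{-1/(N-2)}$. ∎

## 9. What remains open

Theorem 1 leaves a constant factor undetermined, and it does not settle the worst case at unconstrained strict local minima. For systems with $d$ large, the factor multiplying $d^n$ lies between roughly $2^{n/4}$ and $2^n$. I do not claim that rule (d), or the bounds for the logarithmic and fraction penalties, are sharp.
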